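\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\bst}{{\boldsymbol{\theta}}}
\newcommand{\bsxi}{{\boldsymbol{\xi}}}
\newcommand{\bsh}{{\boldsymbol{h}}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Component-by-component Construction of Colourings \\
for Lacunary Distance Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a sequence of positive integers with $n_{j+1}\ge(1+\eps)\,n_j$, Peres
and Schlag showed that $\bbZ$ can be coloured with
$\calO(\eps^{-1}\log(1/\eps))$ colours so that no two integers of the same
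colour differ by a term of the sequence. More than $1/\eps$ colours may be
needed, and it has been open whether the logarithm belongs in the answer
to this problem of Erd\H{o}s. We show that it does not:
$\calO(\eps^{-1}\,4^{\log^*(1/\eps)})$ colours suffice, where $\log^*$ is
the iterated logarithm. The colouring comes from a vector of multipliers,
found by a \emph{component-by-component} (CBC) construction whose search
criterion anticipates the components still to be chosen. For the companion
problem with a single multiplier, we find $\theta$ with
$\|n_j\theta\|\ge c\,\eps\,(\log(1/\eps))^{-2/3}$ for all $j$, where the
previous exponent was~$-1$. Under the weaker hypothesis $n_{j+M}>2n_j$, we
prove that the Peres--Schlag bound $c/(M\log M)$ has the optimal order.
\\[2mm]
\textbf{AMS Subject Classification: }05C15, 05D40, 11B05, 11J71, 42A55.
\end{abstract}

\section{Introduction}

Peres and Schlag \cite{PS10} solved two problems of Erd\H{o}s on lacunary
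sequences up to a logarithmic factor. One problem concerns the chromatic
number of a graph on the integers, and the other concerns Diophantine
approximation. As far as we know, their bounds have remained the best ones,
and it has been open whether they are optimal. We prove here that neither
bound is optimal. For the chromatic number we determine the order up to a
factor that grows more slowly than any fixed iterate of the logarithm.

Our approach resembles the construction of lattice algorithms. Cools, Kuo,
Nuyens and Sloan \cite{CKNS} choose a generating vector one component at a
time. They fix the final dimension at the outset, and each choice is made
with a quadratic criterion that already accounts for the ``future''
components. Our construction has a similar form, for a problem which they do not
consider. None of their theorems is needed.

The rest of the introduction gives the background and explains the method.
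Section~\ref{sec:form} sets up the notation and recalls the known tools.
In Section~\ref{sec:crit} we define the search criterion and bound its
local averages. Sections~\ref{sec:pair} and~\ref{sec:many} turn this bound
into a CBC construction. Section~\ref{sec:one} treats a single multiplier,
and Section~\ref{sec:block} a wider class of sequences. The results are
gathered in the main theorem, Theorem~\ref{thm:main}, in
Section~\ref{sec:conc}.

\subsection{Lacunary sequences and distance graphs}

Let $S=\{n_1<n_2<\cdots\}$ be a finite or infinite set of positive
integers. Two growth conditions appear in the literature:
\begin{itemize}
\item $S$ is \emph{$\eps$-lacunary} if $n_{j+1}\ge(1+\eps)\,n_j$ for all
  $j$. We always take $0<\eps\le1/4$.
\item $S$ is \emph{$M$-block lacunary} if $n_{j+M}>2n_j$ for all $j$.
\end{itemize}
The first condition implies the second with $M=\lceil1/\eps\rceil$. The
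second allows consecutive terms to be very close together.

The \emph{distance graph} of $S$ has vertex set $\bbZ$, with $x$ and $y$
adjacent when $|x-y|\in S$. We write $\chi(S)$ for its chromatic number.
With $\|x\|$ denoting the distance from $x$ to the nearest integer, we also
put
\[
  \kappa(S)\,:=\,\sup_{\theta\in\bbR}\,\inf_{n\in S}\|n\theta\|,
\]
and we call $\theta$ a \emph{multiplier}. Let $\chi(\eps)$ be the supremum
of $\chi(S)$, and $\kappa(\eps)$ the infimum of $\kappa(S)$, over all
$\eps$-lacunary sets. Let $\kappa_{\rm block}(M)$ be the infimum of
$\kappa(S)$ over all $M$-block lacunary sets.

The set $\{1,\ldots,\lfloor1/\eps\rfloor\}$ is $\eps$-lacunary. Its
distance graph contains a clique on $\lfloor1/\eps\rfloor+1$ vertices.
This and Dirichlet's approximation theorem give
\begin{equation}\label{eq:trivial}
  \chi(\eps)>1/\eps \qquad\mbox{and}\qquad \kappa(\eps)<\eps .
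\end{equation}

\subsection{Construction of a single multiplier}

Erd\H{o}s \cite{Erd75} asked in 1975 whether every lacunary sequence has an
irrational multiplier for which $(n_j\theta)$ is not dense modulo one.
Pollington \cite{Pol79} and de Mathan \cite{dM80} showed that it does, and
the positivity of $\kappa(S)$ was later traced back to Khintchine
\cite{Khi26}. In 1987 Erd\H{o}s asked whether $\chi(S)$ is finite.
Katznelson \cite{Kat01} answered this by observing that
$\chi(S)\le\lceil1/\kappa(S)\rceil$; see also \cite{RTV02}.

Attention then turned to the dependence on $\eps$. Katznelson proved
$\kappa(\eps)\ge c\,\eps^2/\log(1/\eps)$, and Akhunzhanov and Moshchevitin
\cite{AM04} obtained $c\,\eps^2$; see also \cite{Dub06}. Using a one-sided
form of the Lov\'asz local lemma, Peres and Schlag \cite{PS10} reached
\begin{equation}\label{eq:PS}
  \kappa_{\rm block}(M)\ge\frac{c}{M\log M},\qquad
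  \kappa(\eps)\ge\frac{c\,\eps}{\log(1/\eps)},\qquad
  \chi(\eps)\le \frac{C\log(1/\eps)}{\eps}.
\end{equation}
The source of the logarithm is easy to describe. The event
$\|n\theta\|<\delta$ is decided over about $\log_2(1/\delta)$ consecutive
binary digits of $\theta$. It therefore interacts with about
$M\log_2(1/\delta)$ similar events, each of probability $2\delta$.

\subsection{Construction of a vector of multipliers}

A colouring can use several multipliers, and then the early ones need not
deal with every term of $S$. They only have to leave a smaller set which
the later ones can handle. Our criterion is designed for that purpose. Each
pair of components replaces a set with $A$ terms per doubling by one with
$\calO((\log A)^9)$ terms per doubling, and it keeps the properties on
which the next two pairs will rely. We obtain
\begin{align*}
  &\chi(\eps)=\calO\big(\eps^{-1}\,4^{\log^*(1/\eps)}\big)
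    &&\mbox{with at most $2\log^*(1/\eps)+1$ multipliers},\\
  &\chi(\eps)=\calO\big(\eps^{-1}\log\log(1/\eps)\big)
    &&\mbox{with three multipliers},\\
  &1/\kappa(\eps)=\calO\big(\eps^{-1}(\log(1/\eps))^{2/3}\big)
    &&\mbox{with one multiplier}.
\end{align*}
Here $\log^*x$ is the number of times $\log_2$ must be applied to $x$ to
reach a value at most~$1$. We do not prove that $\chi(\eps)=\calO(1/\eps)$.

All three bounds use the fact that, for an $\eps$-lacunary set, the events
$\|n\theta\|<\delta$ have small pair correlations on average, even when
$\theta$ is confined to a short interval. Block lacunary sets need not
have this property, and we show that the first bound in \eqref{eq:PS}
cannot be improved.

Besides \cite{PS10}, we draw on the following ideas.
Repeated use of the local lemma, with a parameter replaced by a power of
its logarithm at each step, appears in the work of Leighton, Maggs and Rao
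on packet routing \cite{LMR94}. The link between correlations of dilated
functions and greatest common divisors is classical \cite{Gal49}, as is the
fact that such correlations weaken in higher dimensions \cite{Gal65}. The
example in Section~\ref{sec:block} rests on a theorem of Mykkeltveit
\cite{Myk72}.

\section{Problem formulation and known results}\label{sec:form}

Throughout, $c$ and $C$ are positive absolute constants which may change
from line to line. We write $e(x):=e^{2\pi\mathrm{i}x}$, we denote the
fractional part of $x$ by $\{x\}$, and we put
\[
  S_t\,:=\,S\cap[2^t,2^{t+1}),\qquad t=0,1,2,\ldots.
\]

\subsection{Multipliers and colourings}

We say that $\bst=(\theta_1,\ldots,\theta_d)$ \emph{separates} $S$ with
\emph{moduli} $q_1,\ldots,q_d\in\bbN$ if for every $n\in S$ there is an
index $s$ with $\|n\theta_s\|\ge1/q_s$. Katznelson's observation
\cite{Kat01} takes the following form.

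\begin{lemma}\label{lem:colour}
If some vector separates $S$ with moduli $q_1,\ldots,q_d$, then
$\chi(S)\le q_1\cdots q_d$.
\end{lemma}

\begin{proof}
Give $x\in\bbZ$ the colour $(\lfloor q_s\{x\theta_s\}\rfloor)_{s=1}^d$. If
$x$ and $y$ have the same colour, then $\|(x-y)\theta_s\|<1/q_s$ for all
$s$, so $|x-y|\notin S$.
\end{proof}

For fixed moduli, the vectors that separate a given $n$ form a closed
subset of the compact space $(\bbR/\bbZ)^d$. Our dimensions and moduli will
depend only on $\eps$. It is therefore enough to carry out the
constructions for \emph{finite} sets $S$.

\subsection{Majorants and local averages}

We use Selberg's majorant of an interval, see \cite[Chapter~1]{Mon94}.

\begin{lemma}\label{lem:selberg}
For $0<\Delta<1/2$ and $H\in\bbN$ there is a trigonometric polynomial
$\omega(x)=\sum_{|h|\le H}\hat\omega_h\,e(hx)$ with $\omega\ge0$
everywhere, $\omega(x)\ge1$ for $\|x\|\le\Delta$, and
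\[
  \mu\,:=\,\hat\omega_0\,=\,2\Delta+\frac1{H+1}.
\]
In particular, $|\hat\omega_h|\le\mu$ for all $h$.
\end{lemma}

For $\ell\in\bbZ$, a \emph{cube of level $\ell$} in $\bbR^k$ is a product
of intervals $[i\,2^{-\ell},(i+1)\,2^{-\ell})$ with $i\in\bbZ$. We write
$\avg_QF$ for the mean of $F$ over $Q$. We also need the function
\begin{equation}\label{eq:fejer}
  \phi(x):=\Big(\frac{\sin\pi x}{\pi x}\Big)^2,
  \qquad\mbox{for which}\qquad
  \int_\bbR\phi(x)\,e(xy)\,\rd x=\max(0,1-|y|).
\end{equation}

\begin{lemma}\label{lem:avg}
Let $F(\bst)=\sum_ic_i\,e(\bsxi_i\cdot\bst)$ be a finite sum which is
nonnegative on $\bbR^k$. For every cube $Q$ of level $\ell$ we have
\[
  \avg_QF\,\le\,3^k\sum_{i:\,|\bsxi_i|_\infty\le2^\ell}|c_i|.
\]
\end{lemma}

\begin{proof}
Let $(x_1,\ldots,x_k)$ be the centre of $Q$. Since $\phi\ge1/3$ on
$[-1/2,1/2]$, the indicator of $Q$ is at most
$3^k\prod_s\phi(2^\ell(\theta_s-x_s))$. Multiply by $F$, integrate over
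$\bbR^k$, and use \eqref{eq:fejer}.
\end{proof}

\subsection{Results from \cite{PS10}}

The next lemma is the dyadic sieve of Peres and Schlag. We include the
proof because we need it in two dimensions.

\begin{lemma}\label{lem:sieve}
Let $w\in\bbN$ and $0<p\le1/(8w)$. For $t=0,\ldots,t_1$, let
$X_t\subseteq\bbR^k$ be a union of cubes of level $t+w$ which occupies at
most a proportion $p$ of every cube of level $t-w$. Then some point lies
outside all the sets $X_t$.
\end{lemma}

\begin{proof}
Put $E_t:=[0,2^w)^k$ for $t<0$ and $E_t:=E_{t-1}\setminus X_t$ for
$t\ge0$. We show by induction that the measures satisfy
$|E_t|\ge(1-2p)|E_{t-1}|$. If this holds for all indices below $t$, then
\[
  |E_{t-1}|\,\ge\,(1-2p)^{2w}|E_{t-2w}|\,\ge\,\tfrac12|E_{t-2w}|.
\]
The set $E_{t-2w}$ is a union of cubes of level $t-w$. Hence
$|X_t\cap E_{t-1}|\le p\,|E_{t-2w}|\le2p\,|E_{t-1}|$, as required.
\end{proof}

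\begin{theorem}[Peres and Schlag \cite{PS10}]\label{thm:PS}
If $M\ge4$ and $S$ is $M$-block lacunary, then there is a $\theta$ with
$\|n\theta\|\ge c/(M\log M)$ for all $n\in S$.
\end{theorem}

\section{The search criterion}\label{sec:crit}

We first describe what each step of the construction must hand on to the
next. For a power of two $B$, a \emph{$B$-window} is an interval
$[2^{i/B},2^{(i+1)/B})$ with $i\in\{0,1,2,\ldots\}$. For
$B\le A\le B^{10}$, we call a finite set $S$ \emph{$(A,B)$-regular} if
\begin{enumerate}
\item[(i)] every $B$-window contains at most $A/B$ elements of $S$, and
\item[(ii)] $S$ is $B^{-20}$-lacunary.
\end{enumerate}
By (i), every $b$-window contains at most $A/b$ elements when $b\le B$ is a
power of two. In particular $|S_t|\le A$.

In this section and the next, $S$ is $(A,B)$-regular and $B\ge B_*$, where
$B_*\ge16$ is a sufficiently large absolute constant. Let $b$ be the least
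power of two with $b\ge\log_2B$, and set
\begin{equation}\label{eq:param}
  q:=\big\lceil(A/b^9)^{1/2}\big\rceil,\qquad H:=bq,\qquad
  w:=30\,b,\qquad \sigma:=b^{-20}.
\end{equation}
Take $\omega$ and $\mu$ from Lemma~\ref{lem:selberg} with this $H$ and with
$\Delta:=1/q+1/H$, and put $D:=\mu^2A$. Since $B$ is large, we have
$\sigma B\ge1$, $\Delta<1/2$, $2^w\ge B^{30}$, and
\begin{equation}\label{eq:sizes}
\begin{gathered}
  \frac2q\le\mu\le\frac{2+3/b}{q},\qquad
  \frac{b^9}4\le\frac A{q^2}\le b^9,\qquad
  b^9\le D\le9\,b^9,\\
  \mu H\le3b,\qquad H\le B^6,\qquad 1+\ln H\le6b .
\end{gathered}
\end{equation}

For $\bst=(\theta_1,\theta_2)$ let
$\Omega(\bst):=\omega(\theta_1)\,\omega(\theta_2)$. We say that $n'\in S$
is a \emph{neighbour} of $n$ if $n<n'<(1+\sigma)\,n$. The search criterion
at scale $t$ is
\begin{equation}\label{eq:T}
  T_t(\bst)\,:=\,V_t(\bst)+W_t(\bst),
\end{equation}
where
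\begin{align*}
  V_t(\bst)&\,:=\,\frac{b^4}{D^2}\sum_I
   \bigg(\sum_{n\in S\cap I}\big(\Omega(n\bst)-\mu^2\big)\bigg)^2,\\
  W_t(\bst)&\,:=\,\sum_{n\in S_t}\ \sum_{n'\text{ neighbour of }n}
   \Omega(n\bst)\,\Omega(n'\bst),
\end{align*}
and $I$ runs over the $b$-windows contained in $[2^t,2^{t+1})$. Both terms
serve the future components: $V_t$ secures (i), and $W_t$ secures (ii), for
the elements that $\bst$ fails to separate.

To average the criterion we must count near coincidences between
multiples of elements of~$S$. For $n\in S_t$ and $n'\in S_t\cup S_{t+1}$,
define
\[
  R(n,n')\,:=\,\#\big\{(h,h')\in\{1,\ldots,H\}^2:\
  |hn-h'n'|\le2^{t-w}\big\}.
\]

\begin{lemma}\label{lem:res}
For every $n\in S_t$ we have
\[
  \sum_{n'\in S_t\cup S_{t+1}}R(n,n')^2\,\le\,12\,b\,H^2
  \qquad\mbox{and}\qquad
  \sum_{n'\text{\rm\ neighbour of }n}R(n,n')^2\,\le\,12\,\sigma\,b\,H^2 .
\]
Moreover, $n$ has at most $4\sigma A$ neighbours.
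\end{lemma}

\begin{proof}
If $(h,h')$ is counted by $R(n,n')$, then division by $h'n\ge2^t$ gives
\begin{equation}\label{eq:frac}
  |n'/n-h/h'|\,\le\,2^{-w}.
\end{equation}
Distinct fractions with denominators at most $H$ differ by at least
$H^{-2}>2^{1-w}$. So all pairs counted by $R(n,n')$ represent the same
reduced fraction $a/a'$, and
\[
  R(n,n')\,\le\,H/\max(a,a').
\]
Suppose that two elements $n'<n''$ gave the same fraction. Then
\eqref{eq:frac} would imply
$n''-n'\le2^{1-w}n\le2^{2-w}n'<B^{-20}n'$, contrary to (ii). Each fraction
therefore occurs at most once, and
\[
  \sum_{n'}R(n,n')^2\,\le\,H^2\sum_{a,a'\le H}\frac1{\max(a,a')^2}
  \,\le\,2H^2(1+\ln H)\,\le\,12\,b\,H^2 .
\]

If $n'$ is a neighbour of $n$, then $1+B^{-20}\le n'/n<1+\sigma$. By
\eqref{eq:frac} its fraction satisfies $1<a/a'\le1+2\sigma$, so
$0<a-a'\le2\sigma a$. There are thus at most $2\sigma a$ values of $a'$ for
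each $a$, and the second sum is at most
$H^2\sum_{a\le H}2\sigma/a\le12\,\sigma\,b\,H^2$.

Finally, since $\log_2(1+\sigma)\le2\sigma$, the neighbours of $n$ lie in
at most $2\sigma B+2\le4\sigma B$ of the $B$-windows. By (i) there are at
most $4\sigma A$ of them.
\end{proof}

\begin{lemma}\label{lem:crit}
For every $t\ge0$ and every cube $Q\subset\bbR^2$ of level $t-w$, the
criterion \eqref{eq:T} satisfies
\[
  \avg_QT_t\,\le\,C\,b^{-2}.
\]
\end{lemma}

\begin{proof}
The product $\Omega(n\bst)\,\Omega(n'\bst)$ is a sum of terms indexed by
$\bsh,\bsh'\in\{-H,\ldots,H\}^2$. Each term has frequency $n\bsh+n'\bsh'$
and a coefficient of modulus at most $\mu^4$. In each of the two
coordinates, the inequality $|nh_s+n'h_s'|\le2^{t-w}$ has exactly
$1+2R(n,n')$ solutions, because $h_s$ and $h_s'$ must either both vanish or
have opposite signs. The number of terms which contribute in
Lemma~\ref{lem:avg} is therefore
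\[
  \big(1+2R(n,n')\big)^2\,\le\,1+8R(n,n')^2 .
\]
One of them is the term $\bsh=\bsh'=\boldsymbol{0}$.

The expansion of $(\Omega(n\bst)-\mu^2)(\Omega(n'\bst)-\mu^2)$ consists of
the terms with $\bsh\ne\boldsymbol{0}$ and $\bsh'\ne\boldsymbol{0}$, so at
most $8R(n,n')^2$ of its terms contribute. We apply Lemma~\ref{lem:avg} to
the nonnegative function $V_t$, and then use Lemma~\ref{lem:res} and
\eqref{eq:sizes}:
\[
  \avg_QV_t\,\le\,\frac{72\,b^4\mu^4}{D^2}\sum_{n,n'\in S_t}R(n,n')^2
  \,\le\,\frac{864\,b^5(\mu H)^2}{D}\,\le\,C\,b^{-2}.
\]
In the same way,
\[
  \avg_QW_t\,\le\,9\mu^4A\,\big(4\sigma A+96\,\sigma\,b\,H^2\big)
  \,=\,36\,\sigma D^2+864\,\sigma\,b\,D\,(\mu H)^2\,\le\,C\,b^{-2}.
  \qedhere
\]
\end{proof}

The proof shows why we choose components in pairs. Two components lead to
the sum of $\max(a,a')^{-2}$, which grows only like $\ln H$. One component
would lead to the sum of $\max(a,a')^{-1}$, which grows like $H$.

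\section{A pair of components}\label{sec:pair}

For $\bst\in\bbR^2$, the elements of $S$ which remain to be separated form
the set
\[
  S(\bst)\,:=\,\big\{n\in S:\ \|n\theta_1\|<1/q\ \mbox{ and }\
  \|n\theta_2\|<1/q\big\}.
\]
A random $\bst$ keeps each element with probability $4/q^2$. We show that a
single $\bst$ does almost as well as this at every scale, and leaves a
regular set.

\begin{lemma}\label{lem:thin}
Let $S$ be $(A,B)$-regular with $B\ge B_*$, and let $b$ and $q$ be as in
Section~\ref{sec:crit}. Then there is a $\bst\in\bbR^2$ such that $S(\bst)$
is $(A',b)$-regular, where
\begin{equation}\label{eq:Aprime}
  A'\,:=\,4\Big(1+\frac5b\Big)\frac A{q^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_t$ be the union of those cubes of level $t+w$ on which $T_t\ge1$ at
every point. It is empty for large $t$, since $S$ is finite. By
Lemma~\ref{lem:crit} and Markov's inequality, $X_t$ occupies at most a
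proportion $p:=C\,b^{-2}$ of every cube of level $t-w$. Since $w=30\,b$, we
have $8pw\le1$ when $B_*$ is large. Lemma~\ref{lem:sieve} gives a point
$\bst$ outside all the sets $X_t$.

Fix $t\ge0$. The cube of level $t+w$ that contains $\bst$ also contains a
point $\bst'$ with $T_t(\bst')<1$. For $n\in S(\bst)$ with $n<2^{t+2}$ we
have
\[
  \|n\theta_s'\|\,\le\,1/q+2^{2-w}\,\le\,\Delta\qquad\mbox{for }s=1,2,
\]
and hence $\Omega(n\bst')\ge1$.

All terms of $W_t$ are nonnegative and $W_t(\bst')<1$. So no element of
$S(\bst)\cap S_t$ has a neighbour in $S(\bst)$. As $t$ is arbitrary,
$S(\bst)$ is $b^{-20}$-lacunary.

Next let $I\subseteq[2^t,2^{t+1})$ be a $b$-window. From $V_t(\bst')<1$ and
$|S\cap I|\le A/b$ we obtain
\[
  |S(\bst)\cap I|\,\le\sum_{n\in S\cap I}\Omega(n\bst')
  \,\le\,\frac Db+\frac D{b^2}
  \,\le\,\Big(1+\frac1b\Big)\Big(2+\frac3b\Big)^2\frac A{b\,q^2}
  \,\le\,\frac{A'}b,
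\]
where the last step holds for $b\ge8$. Finally, \eqref{eq:sizes} gives
$b^9\le A'\le8\,b^9$, so $b\le A'\le b^{10}$.
\end{proof}

\section{Many components}\label{sec:many}

We now iterate Lemma~\ref{lem:thin}. As in \cite{CKNS}, the final dimension
and the parameters of all steps are fixed before any component is chosen.

Let $A_0=B_0$ be the power of two with $1/\eps\le B_0<2/\eps$. As long as
$B_i\ge B_*$, let $B_{i+1}$, $q_i$ and $A_{i+1}$ be the numbers $b$, $q$
and $A'$ which belong to $(A,B)=(A_i,B_i)$. Since
$B_{i+1}<2\log_2B_i<B_i$, there is a first index $m$ with $B_m<B_*$. The
dimension is $d:=2m+1$. By Theorem~\ref{thm:PS} there is an absolute
constant $q_*\in\bbN$ such that every $B_*^{-20}$-lacunary set is separated
by one multiplier with modulus $q_*$.

\begin{algorithm}\label{alg}
Given a finite $\eps$-lacunary set $S$, put $S^{(0)}:=S$. For
$i=0,\ldots,m-1$, with the earlier components held fixed, choose
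$(\theta_{2i+1},\theta_{2i+2})$ by applying Lemma~\ref{lem:thin} to
$S^{(i)}$ with the parameters $(A_i,B_i)$, and put
\[
  S^{(i+1)}\,:=\,\big\{n\in S^{(i)}:\ \|n\theta_{2i+1}\|<1/q_i\
  \mbox{ and }\ \|n\theta_{2i+2}\|<1/q_i\big\}.
\]
Finally, choose $\theta_d$ so that $\|n\theta_d\|\ge1/q_*$ for all
$n\in S^{(m)}$.
\end{algorithm}

\begin{theorem}\label{thm:chi}
Every $\eps$-lacunary set $S$ is separated by a vector of dimension
$d=2m+1$, with $m\le\log^*(1/\eps)$ and with moduli
$q_0,q_0,\ldots,q_{m-1},q_{m-1},q_*$. Hence
\[
  \chi(S)\,\le\,q_*\prod_{i=0}^{m-1}q_i^2
  \,\le\,C\,\eps^{-1}\,4^{\log^*(1/\eps)} .
\]
\end{theorem}

\begin{proof}
The dimension and the moduli depend only on $\eps$, so we may assume that
$S$ is finite. Two numbers in the same $B_0$-window have ratio less than
$2^{1/B_0}\le1+\eps$. Thus each $B_0$-window contains at most one element
of $S$, and $S$ is $(A_0,B_0)$-regular. By Lemma~\ref{lem:thin} and
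induction, $S^{(i)}$ is $(A_i,B_i)$-regular for $0\le i\le m$. In
particular $S^{(m)}$ is $B_*^{-20}$-lacunary. Every step of
Algorithm~\ref{alg} can therefore be carried out, and the resulting vector
separates $S$.

By \eqref{eq:Aprime} the product of the moduli telescopes:
\begin{equation}\label{eq:tele}
  \prod_{i=0}^{m-1}q_i^2
  \,=\,4^m\,\frac{A_0}{A_m}\prod_{i=1}^m\Big(1+\frac5{B_i}\Big)
  \,\le\,\frac{2\,e^{10}\,4^m}{\eps\,A_m}.
\end{equation}
Here we used that the $B_i$ are distinct powers of two, so that
$\sum_i1/B_i\le2$.

It remains to bound $m$. Put $x_i:=B_i/4$, so that $x_0<1/\eps$. For $i<m$
we have $x_i\ge4$ and
\[
  x_{i+1}\,<\,1+\tfrac12\log_2x_i\,\le\,\log_2x_i .
\]
The $i$-fold logarithm of $1/\eps$ is therefore at least $x_i>1$ for every
$i<m$, which means that $m\le\log^*(1/\eps)$. Lemma~\ref{lem:colour}
completes the proof.
\end{proof}

We can also stop after the first pair. For small $\eps$, the set $S^{(1)}$
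has at most $A_1$ elements in each interval $[2^t,2^{t+1})$, so it is
$2\lceil A_1\rceil$-block lacunary. By Theorem~\ref{thm:PS}, a third
multiplier separates it with a modulus of size $\calO(A_1\log A_1)$. Since
$q_0^2=\calO(1/(\eps A_1))$ and $A_1\le B_1^{10}$, three multipliers give a
colouring with $\calO(\eps^{-1}\log\log(1/\eps))$ colours.

\section{A single component}\label{sec:one}

With one multiplier there are no later components, but there are later
binary digits. We use a second moment to control how many elements of $S$
still threaten an interval some way before they are sieved out. This
requires the sum of the numbers $R(n,n')$ in place of the sum of their
squares. We estimate it by a standard device, H\"older's inequality with a
high moment of a Dirichlet polynomial.

In this section $S$ is finite and $\eps$-lacunary, and
$K:=\lceil1/\eps\rceil$, so that $|S_t|\le K$.

\begin{lemma}\label{lem:energy}
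Let $H,r,v\in\bbN$ satisfy $2^v\ge4\max(H^r,K)$. Let $\mathcal{E}$ be the
number of quadruples with $n,n'\in S_t$ and $h,h'\in\{1,\ldots,H\}$ such
that $|hn-h'n'|\le2^{t-v}$. Then
\[
  \mathcal{E}\,\le\,2\,K^{1+1/r}\,H\,(1+r\ln H)^r .
\]
\end{lemma}

\begin{proof}
Put $U:=2^{v-1}$, and let $\nu$ be the probability measure with density
$\phi(x/U)/U$. By \eqref{eq:fejer} we have
$\int e(xy)\,\rd\nu(x)=\max(0,1-U|y|)$. Define
\[
  P(x):=\sum_{h=1}^He(x\ln h)\qquad\mbox{and}\qquad
  N(x):=\sum_{n\in S_t}e(x\ln n).
\]
Each quadruple counted by $\mathcal{E}$ has
$|\ln(hn)-\ln(h'n')|\le2^{-v}$, so it contributes at least $1/2$ to
$\int|PN|^2\,\rd\nu$. The other contributions are nonnegative. Hence
$\mathcal{E}\le2\int|PN|^2\,\rd\nu$.

Since $U\ln(1+\eps)\ge1$, we have $\int|N|^2\,\rd\nu=|S_t|\le K$. The
logarithms of distinct positive integers up to $H^r$ differ by at least
$H^{-r}\ge1/U$. Writing $\tau_r$ for the $r$-fold divisor function, we
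deduce that
\[
  \int|P|^{2r}\,\rd\nu\,\le\sum_{j\le H^r}\tau_r(j)^2
  \,\le\sum_{j\le H^r}\tau_{r^2}(j)\,\le\,H^r(1+r\ln H)^{r^2}.
\]
H\"older's inequality and $|N|\le K$ now give
\[
  \int|PN|^2\,\rd\nu\,\le\,
  \Big(K^2\!\int|P|^{2r}\,\rd\nu\Big)^{1/r}
  \Big(\int|N|^2\,\rd\nu\Big)^{1-1/r}
  \le\,K^{1+1/r}H\,(1+r\ln H)^r .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:one}
For every $\eps$-lacunary set $S$ there is a $\theta$ such that
\[
  \|n\theta\|\,\ge\,c\,\eps\,(\log(1/\eps))^{-2/3}
  \qquad\mbox{for all }n\in S.
\]
\end{theorem}

\begin{proof}
By compactness and Theorem~\ref{thm:PS}, we may assume that $S$ is finite
and that $\eps$ is sufficiently small. Set
\[
  r:=\big\lceil(\log_2K)^{1/3}\big\rceil,\qquad p:=\frac1{8r^2},\qquad
  u_1:=6r^2,\qquad u_2:=4r^4,
\]
and choose $w\in\bbN$ so that $\delta:=2^{-w}$ satisfies
$p/400<K\delta\le p/200$. Since $r$ is large, $u_1+3\le w\le2r^3$. It is
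enough to find $\theta$ with $\|n\theta\|\ge\delta$ for all $n\in S$.

Let $X_t$ be the union of the intervals of level $t+w+1$ which contain a
point with $\|n\theta\|<\delta$ for some $n\in S_t$. Every $\theta\in X_t$
then satisfies $\|n\theta\|<2\delta$ for some $n\in S_t$. Put
$E_t:=[0,2^{u_2})$ for $t<0$ and $E_t:=E_{t-1}\setminus X_t$ for $t\ge0$.
For $t\ge-u_2$, the set $E_t$ is a union of intervals of level $t+w+1$. We
prove by induction that
\begin{equation}\label{eq:ind}
  |E_t|\,\ge\,(1-p)\,|E_{t-1}|.
\end{equation}
This implies the theorem, since $S$ is finite. Suppose that \eqref{eq:ind}
holds for all indices below $t$. As $1-p\ge2^{-2p}$, we have
\begin{equation}\label{eq:back}
  |E_{t-u_1}|\le3\,|E_{t-1}|\qquad\mbox{and}\qquad
  |E_{t-u_2}|\le2^{r^2}|E_{t-1}|.
\end{equation}

Take $\omega$ from Lemma~\ref{lem:selberg} with
$\Delta:=2^{u_1+1}\delta\le1/4$ and $H:=1/\Delta$, so that $\mu\le3\Delta$.
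Define
\[
  G(\theta)\,:=\,\sum_{n\in S_t}\big(\omega(n\theta)-\mu\big).
\]
Let $I$ be an interval of level $t-u_1+w+1$, and let $n\in S_t$. The
interval $nI$ has length between $2^{u_1-1}\delta$ and $2^{u_1}\delta<1$.
So the points with $\|n\theta\|<2\delta$ occupy at most a proportion
$2^{3-u_1}$ of $I$. If there are any such points, then
$\|n\theta\|\le\Delta$, and hence $\omega(n\theta)\ge1$, on all of $I$.
Therefore
\[
  |X_t\cap I|\,\le\,2^{3-u_1}\int_I\sum_{n\in S_t}\omega(n\theta)\,\rd\theta
  \,\le\,48\,K\delta\,|I|+2^{3-u_1}\int_I|G(\theta)|\,\rd\theta .
\]
We sum over the intervals $I$ which make up $E_{t-u_1}$. Since
$E_{t-1}\subseteq E_{t-u_1}\subseteq E_{t-u_2}$, this gives
\begin{equation}\label{eq:split}
  |X_t\cap E_{t-1}|\,\le\,48\,K\delta\,|E_{t-u_1}|
  +2^{3-u_1}\int_{E_{t-u_2}}|G(\theta)|\,\rd\theta .
\end{equation}

The set $E_{t-u_2}$ is a union of intervals $Q$ of level $t-v$, where
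$v:=u_2-w-1\ge2r^4+2$. Lemma~\ref{lem:energy} applies, because
$H\le2^{2r^3}$ and $K\le2^{r^3}$. The expansion of $G^2$ has
$2\mathcal{E}$ terms whose frequency is at most $2^{t-v}$ in modulus. For
large $r$, Lemma~\ref{lem:avg} thus yields
\[
  \avg_QG^2\,\le\,6\mu^2\mathcal{E}
  \,\le\,108\,K\Delta\,K^{1/r}(1+r\ln H)^r
  \,\le\,2^{u_1+1}\,2^{r^2}(2r^4)^r\,\le\,2^{8r^2}.
\]
By the Cauchy--Schwarz inequality, the integral in \eqref{eq:split} is at
most $2^{4r^2}|E_{t-u_2}|$. Using \eqref{eq:back}, we conclude that
\[
  |X_t\cap E_{t-1}|\,\le\,\big(144\,K\delta+2^{3-r^2}\big)\,|E_{t-1}|
  \,\le\,p\,|E_{t-1}|,
\]
which proves \eqref{eq:ind}.
\end{proof}

\section{Block lacunary sequences}\label{sec:block}

We finally show that Theorem~\ref{thm:PS} is optimal in the generality in
which it is stated. The binary de Bruijn graph of order $w$ has the binary
words of length $w$ as vertices, with an arc from $x_1\cdots x_w$ to
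$x_2\cdots x_{w+1}$ for all bits $x_1,\ldots,x_{w+1}$. Mykkeltveit
\cite{Myk72} proved that there is a set of
\[
  Z\,:=\,\frac1w\sum_{i=1}^w2^{\gcd(i,w)}
\]
vertices which meets every directed cycle. For $w\ge4$ we have
$Z\le2^w/w+2^{w/2}\le2^{w+1}/w$.

\begin{lemma}\label{lem:unavoid}
There are intervals $J_1,\ldots,J_Z\subset[0,1)$ of level $w$ such that,
for every $x\in\bbR$, we have $\{2^ix\}\in J_1\cup\cdots\cup J_Z$ for some
$i\in\{0,\ldots,2^w\}$.
\end{lemma}

\begin{proof}
Identify each word of length $w$ with the interval of numbers in $[0,1)$
whose binary expansion starts with that word, and take Mykkeltveit's set.
The points $\{2^ix\}$ with $0\le i\le2^w$ trace a walk of $2^w$ steps in a
graph with $2^w$ vertices. This walk contains a directed cycle.
\end{proof}

The intervals $J_l$ need not be close to an integer. We move them there by
adding small integers to the terms of a geometric progression. The right
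integers depend on $\theta$, so we include every possible choice in turn.

\begin{theorem}\label{thm:block}
For every $M\ge16$ there is an $M$-block lacunary sequence $(n_j)$ such
that
\[
  \liminf_{j\to\infty}\|n_j\theta\|\,\le\,\frac8{M\log_2M}
  \qquad\mbox{for all }\theta\in\bbR .
\]
\end{theorem}

\begin{proof}
Let $w\ge4$ be the largest integer with $2^{w+2}/w\le M$. Then $2Z\le M$
and $2^{w+3}>M(w+1)$. The second inequality implies $w+1>\log_2M$, and
hence $2^{-w}<8/(M\log_2M)$.

Let $F_1,F_2,\ldots$ be a list of the $Z$-element sets of positive
integers in which every such set occurs infinitely often. Choose positive
integers $N_k$, divisible by $k!$, with $N_k>2\max F_k$ and
$N_{k+1}\ge2^{2^w+1}N_k$. Put
\[
  S\,:=\,\big\{2^iN_k+f:\ k\ge1,\ 0\le i\le2^w,\ f\in F_k\big\}.
\]
This set consists of clusters of $Z$ elements. The cluster with base
$y=2^iN_k$ lies in $(y,3y/2)$, and each base is at least twice the previous
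one. Hence $n_{j+2Z}>2n_j$, and $S$ is $M$-block lacunary.

Let $\theta$ be irrational. Its multiples are dense modulo one, so there
are positive integers $f_1,\ldots,f_Z$ with $\{-f_l\theta\}\in J_l$. They
are distinct because the $J_l$ are disjoint. Consider any of the infinitely
many $k$ with $F_k=\{f_1,\ldots,f_Z\}$. Lemma~\ref{lem:unavoid} with
$x=N_k\theta$ gives $i$ and $l$ with $\{2^iN_k\theta\}\in J_l$, and then
\[
  \|(2^iN_k+f_l)\,\theta\|\,<\,2^{-w}.
\]
If $\theta$ is rational, then for infinitely many $k$ its denominator
belongs to $F_k$ and divides $N_k$. In that case $\|n\theta\|=0$ for
infinitely many $n\in S$.
\end{proof}

\section{Conclusion}\label{sec:conc}

Theorems~\ref{thm:chi}, \ref{thm:one} and~\ref{thm:block}, together with
\eqref{eq:trivial} and Theorem~\ref{thm:PS}, give the main result.

\begin{theorem}\label{thm:main}
For $0<\eps\le1/4$ and $M\ge16$, the lower and upper bounds in the
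following table hold up to absolute constant factors. The last column
shows the previous value of the bound which is improved here.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Quantity & Lower bound & Upper bound & Previously\\
\hline\hline
$\chi(\eps)$ & $\eps^{-1}$ & $\eps^{-1}\,4^{\log^*(1/\eps)}$
  & upper: $\eps^{-1}\log(1/\eps)$\\
\hline
$1/\kappa(\eps)$ & $\eps^{-1}$ & $\eps^{-1}(\log(1/\eps))^{2/3}$
  & upper: $\eps^{-1}\log(1/\eps)$\\
\hline
$1/\kappa_{\rm block}(M)$ & $M\log M$ & $M\log M$ & lower: $M$\\
\hline
\end{tabular}
\end{center}
In particular, $\eps\,\chi(\eps)$ grows more slowly than every fixed
iterate of the logarithm of $1/\eps$, and $\kappa_{\rm block}(M)$ has the
exact order $1/(M\log M)$.
\end{theorem}

This decides, for each of the three bounds in \eqref{eq:PS}, whether it is
optimal: the first is, and the other two are not. Two gaps remain.

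We do not know whether $\eps\,\chi(\eps)$ is bounded. In our construction a
component with modulus $q$ multiplies the number of colours by $q$, but it
keeps a proportion of about $2/q$ of the elements. This accounts for the
factor $4^m$ in \eqref{eq:tele}. To remove it along these lines, one would
have to manage with a bounded number of components.

We also do not know the order of $\kappa(\eps)$. Theorem~\ref{thm:block}
shows that any further progress must, like Theorem~\ref{thm:one}, use the
gaps between consecutive terms and not just the number of terms in each
interval $[2^t,2^{t+1})$.

\end{document}
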